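# Skyrmions and Faddeev knots of every charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Skyrme energy on $\mathbb R^3$, with any positive pion mass, has a minimizer in every topological degree. The same holds for the massive Faddeev energy and every Hopf charge. For the massless Skyrme energy we obtain minimizers of degree $2$ and of infinitely many other degrees. No symmetry or regularity is assumed. The main step is a unique continuation theorem for finite-energy minimizers, which lets us exclude dichotomy in the profile decomposition.

## 1. Introduction

Concentration-compactness [L], in the form of Mariş's profile decomposition for measures [Ma], describes how a minimizing sequence can split into pieces that move apart. The hard part in applications is to decide whether splitting occurs. We settle this for two classical models.

Let $n\in\{2,3\}$, $m\ge0$ and $e=(1,0,\dots,0)\in S^n\subset\mathbb R^{n+1}$. For a matrix $F$, let $M(F)$ be the list of its $2\times2$ minors. Put
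$$
W(F)=|F|^2+|M(F)|^2,\qquad E(u)=\int_{\mathbb R^3}W(Du)+m^2|u-e|^2 ,
$$
$$
X=\{u\in H^1_{\rm loc}(\mathbb R^3;S^n):\ u-e\in L^6,\ E(u)<\infty\}.
$$
The $L^6$ condition only fixes the value at infinity. Other positive coupling constants reduce to these by scaling.

For $n=3$ this is the **Skyrme model** with pion mass $m$. Its charge is the degree
$$
Q(u)=\frac1{2\pi^2}\int J_u,\qquad J_u=\det(u,\partial_1u,\partial_2u,\partial_3u).
$$
For $n=2$ it is the **Faddeev model**. Its charge is the Hopf invariant
$$
Q(u)=\frac1{16\pi^2}\int b_u\cdot\operatorname{curl}(-\Delta)^{-1}b_u ,
$$
where $b_u$ is the vector field dual to the pulled-back area form. The charge is an integer for every $u\in X$: see [EM] for $n=3$ and [LY1, HLY] for $n=2$. Set
$$
I_k=\inf\{E(u):u\in X,\ Q(u)=k\}.
$$
A *minimizer* is a map $u\in X$ with $E(u)=I_{Q(u)}$.

### Previous results

For the massless Skyrme model, $I_{\pm1}$ is attained, by work of Esteban [E], Esteban–Müller [EM] and Lin–Yang [LY1]. For $|k|\ge2$, existence has been conditional since 1986 on strict subadditivity inequalities such as $I_{k+l}<I_k+I_l$.

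Manton, Schroers and Singer [MSS], building on ideas of Skyrme and of Castillejo–Kugler, proved that two massless Skyrmions can be oriented so as to attract. They need two hypotheses. The solutions must have Hölder continuous, decaying derivatives, which they point out is not known for minimizers. Also, the orders of the leading multipoles must differ by at most two.

To my knowledge, $I_k$ was not known to be attained in the Skyrme model for any $|k|\ge2$ and any $m\ge 0$. For the massless Faddeev model, Lin and Yang proved attainment for an unspecified infinite set of charges [LY1] and for $k=\pm1$ [LY2].

### New results

**Theorem A.** *Let $m>0$ and $n\in\{2,3\}$. Then $I_k$ is attained for every $k\in\mathbb Z$, and*
$$
I_{k+l}<I_k+I_l\qquad\text{for all }k,l\ne0 .
$$
*Every minimizing sequence has a subsequence which, after translations, converges to a minimizer $u$, in the sense that $u_j-u\to0$ in $H^1$ and $M(Du_j)\to M(Du)$ in $L^2$.*

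**Theorem B.** *Let $m=0$ and $n=3$. Then $I_{\pm2}$ is attained. Every nonzero integer is a sum of distinct integers $k$ for which $I_k$ is attained. In particular, there are infinitely many such $k$.*

**Theorem C.** *Let $m\ge0$ and $n\in\{2,3\}$. A nonconstant minimizer $u$ is real analytic outside some ball, and every level set $\{u=p\}\subset\mathbb R^3$ has measure zero.*

We do not prove attainment for all charges when $m=0$, nor smoothness of minimizers on all of $\mathbb R^3$.

Two solitons attract through their tails, so the central problem is to show that a minimizer has a tail. A priori it could be singular and equal to $e$ outside a compact set. We exclude this with two tools. One is an $L^\infty$ estimate, proved by retracting thin spikes of a map along a tree (§3). The other is a monotonicity estimate in the target, which makes the quartic term negligible near a level set (§5).

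Throughout, $E(u;G)$ is the energy in a set $G$, and suprema are essential suprema.

## 2. Charge and profile decomposition

For $n=3$ we have $6|J_u|\le W(Du)$, so $E\ge12\pi^2|Q|$. For $n=2$ we have $|b_u|=|M(Du)|\le|Du|^2$, so $\int|b_u|^{3/2}\le E(u)$. The bilinear form defining $Q$ is bounded on $L^{3/2}$, by the Hardy–Littlewood–Sobolev inequality. In both cases, integrality gives:

* **(Q1)** There is $c>0$ such that $Q(u)\neq0$ implies $E(u)\ge c$.
* **(Q2)** For each $u\in X$ there is $\varepsilon>0$ such that $Q(v)=Q(u)$ whenever $v\in X$ agrees with $u$ outside a set $G$ with $E(u;G),E(v;G)\le\varepsilon$.

The forms $du^a\wedge du^b$ are closed and lie in $L^2$, so they can be tested against $H^1$ functions. Hence, for $\eta\in C_c^\infty(\mathbb R^3)$ and a smooth $2$-form $\beta$ on $\mathbb R^{n+1}$,
$$
\int\eta\,u^*d\beta=-\int d\eta\wedge u^*\beta. \tag{2.1}
$$

Write $u_j\rightharpoonup u$ if the energies are bounded and $u_j\to u$ in $L^2_{\rm loc}$. Then $Du_j$, $M(Du_j)$ and, for $n=2$, $b_{u_j}$ converge weakly in $L^2$ to the corresponding quantities for $u$. The $3\times3$ minors are bounded in $L^{4/3}$ and converge in distributions by (2.1). Thus, for $n=3$, $J_{u_j}\to J_u$ weakly in $L^{4/3}$.

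Let $\nu_u=(W(Du)+|u-e|^6)\,dx$. Its mass is at most $E(u)+CE(u)^3$.

**Lemma 2.1.** *For each $\varepsilon>0$ there are constants $R,C$ and a translation-covariant assignment of functions $q_u:\mathbb R^3\to\mathbb R$ to maps $u\in X$ such that*
$$
\Big|Q(u)-\int q_u\Big|\le\varepsilon\big(E(u)+E(u)^2\big),\qquad |q_u(z)|\le C\nu_u(B_R(z))^2,
$$
*and $q_{u_j}\to q_u$ pointwise whenever $u_j\rightharpoonup u$.*

*Proof.* Fix $\eta\in C_c^\infty(B_1)$ with integral $1$.

Let $n=2$. Then $Q=\int b_u\cdot(\mathcal K*b_u)$, where $\mathcal K$ is continuous away from $0$ and $|\mathcal K(x)|\le C|x|^{-2}$. Write $\mathcal K=\mathcal K_0+\mathcal K_1+\mathcal K_2$, with $\mathcal K_0\in C_c$ and $\|\mathcal K_1\|_1,\|\mathcal K_2\|_\infty\le\varepsilon$. Then
$$
q_u(z)=\int\eta(x-z)\,b_u\cdot(\mathcal K_0*b_u)\,dx
$$
has the required properties.

Let $n=3$ and $O=\{y\in S^3:y\cdot e<0\}$. Take $\zeta\in C_c^\infty(O)$ with integral $1$, and set
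$$
q_u(z)=\int\eta(x-z)\zeta(u)J_u\,dx .
$$
The form $(\zeta-1/(2\pi^2))\,\mathrm{vol}$ is exact and $M(Du)\in L^1$. So (2.1), with cutoffs tending to $1$, gives $\int q_u=Q(u)$. The convergence property follows from that of $J_u$.

It remains to bound $q_u(0)$ by $C\nu^2$, where $\nu=\nu_u(B_1)$. This is clear if $\nu\ge1$, so assume $\nu<1$. By the area formula, the push-forward of $\eta J_u\,dx$ under $u$ has a density $g$ that vanishes outside a set of measure at most $\nu/6$. By (2.1),
$$
|Dg|(O)\le C\int_{B_1\cap u^{-1}(O)}|M(Du)| .
$$
Sobolev's inequality for $(|u-e|-1)_+$ gives $|B_1\cap u^{-1}(O)|\le C\nu^3$. Since $g$ vanishes on more than half of $O$, Poincaré's inequality in $BV(O)$ yields
$$
|q_u(0)|\le C\|g\|_{L^1(O)}\le C\nu^{1/2}\nu^{3/2}.\qquad\square
$$

We use the following direct consequence of [Ma, Theorem 1.5]. Let $\nu_j$ be positive measures on $\mathbb R^3$ of bounded mass. Along a subsequence, there are at most countably many sequences $(x_j^i)_j$, whose mutual distances tend to infinity, such that for every $R$
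$$
\lim_{l\to\infty}\limsup_{j\to\infty}\ \sup\{\nu_j(B_R(z)):\ |z-x^i_j|\ge l\text{ for all }i\le l\}=0. \tag{2.2}
$$

**Lemma 2.2.** *Let $E(u_j)$ be bounded, let $(x_j^i)$ be as above for $\nu_j=\nu_{u_j}$, and suppose $u_j(\cdot+x_j^i)\rightharpoonup u^i$. Then*
$$
\sum_iE(u^i)\le\liminf_j E(u_j),\qquad Q(u_j)=\sum_iQ(u^i)\ \text{ for large }j .
$$

*Proof.* The first claim is lower semicontinuity on disjoint balls. By (Q1), only finitely many $Q(u^i)$ are nonzero.

The integrals $\int\nu_j(B_R(z))\,dz$ are bounded. So the integral of $|q_{u_j}|$ outside $\bigcup_{i\le l}B_l(x_j^i)$ is at most a constant times the supremum in (2.2). Inside these balls, dominated convergence applies. Hence $\int q_{u_j}\to\sum_i\int q_{u^i}$. Now take $\varepsilon$ small in Lemma 2.1 and use integrality. $\square$

For $k\ne0$, a *$k$-family* is a finite family of maps in $X$ with nonzero charges summing to $k$. Let $I_k^*\le I_k$ be the infimum of the total energy of $k$-families.

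**Corollary 2.3.** *$I_k^*$ is attained, and every member of an optimal family is a minimizer.*

*Proof.* By (Q1), the families in a minimizing sequence have bounded size. Pass to a subsequence and apply Lemma 2.2 to each member. The profiles of nonzero charge form an optimal family. A member that is not a minimizer could be replaced by a map of the same charge and smaller energy. $\square$

## 3. A supremum bound for minimizers

In §§3–4, the constants $C$ depend only on $m$.

### 3.1 The equation

Write
$$
\tfrac12W'(F)=P(F)=F+N(F),\qquad N(F)=|F|^2F-FF^TF .
$$
If $F$ has singular values $\lambda_1,\lambda_2,\lambda_3$, those of $N(F)$ are $\lambda_1(\lambda_2^2+\lambda_3^2)$ and its cyclic permutations. Therefore
$$
|N(F)|\le C|F||M(F)|,\qquad 0\le N(F)F^T\le|M(F)|^2\,\mathrm{Id},\qquad N(F):F=2|M(F)|^2. \tag{3.1}
$$

Let $u$ be a minimizer. By (Q2), there is $r_0\in(0,1]$ such that $u$ minimizes $E$ among *all* maps of $X$ that agree with it outside a ball of radius $4r_0$.

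Let $\phi(x)=Z(x,u(x))$, where $Z$ is smooth and compactly supported in $x$. The energy density of $(u+t\phi)/|u+t\phi|$ and its $t$-derivative are bounded by a multiple of $1+W(Du)$. Differentiating, and using a partition of unity, we get
$$
\int P(Du):D\phi=\int\Big[\big(|Du|^2+2|M(Du)|^2\big)u+m^2\big(e-(u\cdot e)u\big)\Big]\cdot\phi. \tag{3.2}
$$

A *rescaling* of $u$ is a map
$$
v(x)=r^{-1}\big(u(x_0+rx)-p\big),\qquad r\le r_0,\quad p\in S^n .
$$
It takes values in a sphere $\Sigma$ of radius $1/r\ge1$ that passes through $0$. In $B_4$ it minimizes $\int W(Dv)+V(v)$, where $0\le V\le4m^2$. For test functions of the above form,
$$
\int P(Dv):D\phi=\int g\cdot\phi,\qquad |g|\le Cr(1+W(Dv)). \tag{3.3}
$$
Let $f:\Sigma\to[0,\pi/r]$ be the geodesic distance from $0$.

### 3.2 Retracting spikes along a tree

An $H^1$ map on a surface can have long thin spikes. Removing them by linear interpolation may cost too much quartic energy. We instead approximate the spikes by a tree and retract along that tree, which costs no quartic energy. The construction is a quantitative Sobolev analogue of the factorization of rank-one Lipschitz maps through trees [WY].

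**Lemma 3.1.** *There are absolute constants $c_1,C>0$ with the following property. Let $\Gamma$ be a round $2$-sphere of radius in $[1,4]$, and let $v\in H^1(\Gamma;\Sigma)$. Suppose $\Lambda\ge1$, $\kappa\ge0$, $0<h\le1$ and $\mu>0$ satisfy*
$$
\int_\Gamma W(Dv)\le\Lambda,\qquad |\{f(v)>\kappa\}|\le\mu,\qquad \ell:=(\Lambda/h)^{1/2}\mu^{1/4}\le c_1h .
$$
*Then there is $H\in H^1(\Gamma\times(0,2\ell);\Sigma)$ such that*
$$
H(\cdot,0)=v,\qquad f(H(\cdot,2\ell))\le\kappa+3h,\qquad\int W(DH)\le C\Lambda\ell .
$$

*Proof.* Smooth maps are dense in $H^1(\Gamma;\Sigma)$ [SU]. Take smooth $v_i\to v$ in $H^1$. Then $M(Dv_i)\to M(Dv)$ in $L^1$. For large $i$, the map $w=v_i$ satisfies
$$
\int|Dw|^2\le2\Lambda,\qquad|\{f(w)>\kappa+h\}|\le2\mu,\qquad\|M(Dw)-M(Dv)\|_1\le\ell^2 .
$$
We first construct a homotopy for $w$.

*Step 1: isolating the spikes.* By Sard's theorem and the coarea formula, $f(w)$ has a regular value $\kappa'\in(\kappa+h,\kappa+2h)$ whose level set has length at most $2h^{-1}\sqrt{\Lambda\mu}=2\ell^2/\sqrt\Lambda$.

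This level set consists of finitely many disjoint smooth Jordan curves. Each bounds a small disc, of area at most $C$ times its squared length. These discs are nested or disjoint. Let $A$ be the union of the open discs, and let $K=\Gamma\setminus A$.

The interior of $K$ is connected, misses the level set, and has area greater than $2\mu$. Thus $f(w)\le\kappa'$ on $K$. Moreover,
$$
|A|\le C\ell^4/\Lambda,\qquad\int_A|M(Dw)|\le(|A|\Lambda)^{1/2}+\ell^2\le C\ell^2. \tag{3.4}
$$

*Step 2: intrinsic distance.* Let $d(x)$ be the infimum of the lengths of $w\circ\gamma$, over Lipschitz paths $\gamma$ from $x$ to $K$. The function $d$ is Lipschitz and vanishes on $K$. At almost every point, $|Dd\,\xi|\le|Dw\,\xi|$ for all $\xi$. Hence
$$
Dd=\theta\cdot Dw\quad\text{with }|\theta|\le1. \tag{3.5}
$$
By the Sobolev–Poincaré inequality and (3.4), $\|d\|_2\le C\|Dd\|_1\le C\ell^2$.

For $t>0$, every point of $\{d<t\}$ is joined to $K$ inside that set. So $\{d<t\}$ is connected, and so is $\{d\le t\}=\bigcap_{t'>t}\overline{\{d<t'\}}$. On a $2$-sphere, each component of the complement of a compact connected set has connected boundary. This applies to every component of $\{d>t\}$.

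If $\tau$ is a unit vector with $Dd\,\tau=0$, then (3.5) gives $|Dd|\,|\partial_\tau w|\le|M(Dw)|$. By the coarea formula and (3.4),
$$
\int_0^\infty\mathcal H^1\big(w(\{d=t\})\big)\,dt\le C\ell^2 .
$$
For $j\ge1$, choose $t_j\in(j\ell,(j+\frac12)\ell)$ at which the integrand is at most $C\ell$. If $O$ is a component of $\{d>t_j\}$, then $w(\partial O)$ is connected, so its diameter is at most $C\ell$.

*Step 3: the tree.* For each such $O$, choose one point of $w(\partial O)$, and call it $y_j(x)$ for all $x\in O$. An almost shortest path from $x$ to $K$ meets $\partial O$ with at least $t_j$ of its length remaining. Therefore
$$
|w(x)-y_j(x)|\le d(x)-t_j+C\ell .
$$
If $d(x)>t_{j+1}$, apply this at the boundary point used to define $y_{j+1}(x)$. That point lies in $O$, so $|y_{j+1}(x)-y_j(x)|\le C\ell$.

For $d(x)>t_1$, define $\gamma_x:[0,d(x)]\to\Sigma$ as follows.

* If $s\le t_2$, put $\gamma_x(s)=y_1(x)$.
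* If $t_j<s\le t_{j+1}$ with $j\ge2$, let $\gamma_x(s)$ be the point at fraction $(s-t_j)/(t_{j+1}-t_j)$ of the short geodesic from $y_{j-1}(x)$ to $y_j(x)$.

Then $\gamma_x$ is $C$-Lipschitz and $|\gamma_x(d(x))-w(x)|\le C\ell$. For fixed $s$, the point $\gamma_x(s)$ is constant as $x$ ranges over any connected subset of $\{d>t_1,\ d\ge s\}$.

On $\{d>t_1\}\times[0,2\ell]$, put
$$
\sigma(x,z)=d(x)\min(1,2-z/\ell),\qquad T(x,z)=\gamma_x(\sigma(x,z)).
$$
Along a short segment, compare $T$ with the constant $\gamma_x(\min\sigma)$. This gives $\operatorname{osc}T\le C\operatorname{osc}\sigma$ on the segment. Thus $T$ is locally Lipschitz, and almost everywhere
$$
DT=\theta'\otimes D\sigma\quad\text{with }|\theta'|\le C. \tag{3.6}
$$

*Step 4: the homotopy.* Let $\chi$ be $0$ on $[0,3\ell/2]$, equal to $1$ on $[2\ell,\infty)$, and affine in between. Let $\mathrm{pr}$ be the nearest-point projection onto $\Sigma$. Define
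$$
H_i=\mathrm{pr}\big(w+\min(z/\ell,1)\,\chi(d)\,(T-w)\big).
$$

For $z\le\ell$ we have $|T-w|\le C\ell$, so $H_i$ is well defined if $c_1$ is small. In this range, (3.5) and (3.6) give $D_xH_i=\Theta Dw$ with $|\Theta|\le C$, and $|\partial_zH_i|\le C$.

For $z\ge\ell$ there are two cases. Where $d\le t_2$, the map $H_i$ does not depend on $z$. Where $d>t_2$, it equals $T$, whose differential has rank at most one. Altogether,
$$
|DH_i|\le C(1+|Dv_i|+d/\ell),\qquad|M(DH_i)|\le C\big(|Dv_i|+|M(Dv_i)|\big). \tag{3.7}
$$
Also $H_i(\cdot,0)=v_i$. The values of $H_i(\cdot,2\ell)$ lie within $C\ell$ of $w(K)$, hence in $\{f\le\kappa+3h\}$ if $c_1$ is small.

*Step 5: the limit.* By (3.7), $\int|DH_i|^2\le C\Lambda\ell$. Let $H$ be a weak $H^1$ limit of a subsequence. It has the required traces. The $2\times2$ minors converge in distributions, and the right side of the second inequality in (3.7) converges in $L^1$. Hence $|M(DH)|\le C(|Dv|+|M(Dv)|)$ almost everywhere. Squaring and integrating completes the proof. $\square$

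### 3.3 De Giorgi iteration

**Proposition 3.2.** *Let $v$ be a rescaling of a minimizer, let $1\le s<t\le4$, and put $\mathcal E=\int_{B_t}W(Dv)+|v|^2$. Then*
$$
\sup_{B_s}|v|\le\frac C{t-s}\big(\mathcal E^{1/4}+\mathcal E^{7/12}\big).
$$

*Proof.* Put $\rho=\min(f(v),\pi/(2r))$, which is comparable to $|v|$. Let $\Lambda=1+\mathcal E$ and $\Lambda_a=\Lambda+\int_{\partial B_a}W(Dv)$. We claim that, for almost every $a\in(s,t)$ and all $\kappa\ge0$ and $0<h\le1$,
$$
\int_{B_a}|\nabla(\rho-\kappa-3h)_+|^2\le C\Big(\frac{\Lambda_a}h\Big)^{3/2}\mathcal H^2(\partial B_a\cap\{\rho>\kappa\})^{1/4}+C|B_a\cap\{\rho>\kappa\}|. \tag{3.8}
$$

We may assume $\kappa+3h<\pi/(2r)$. Take any $\mu>\mathcal H^2(\partial B_a\cap\{\rho>\kappa\})$, and put $\ell=(\Lambda_a/h)^{1/2}\mu^{1/4}$. If $\ell>c_1h$, the left side of (3.8) is at most $\Lambda_a\le C(\Lambda_a/h)^{3/2}\mu^{1/4}$.

Otherwise, let $H$ be given by Lemma 3.1 on $\partial B_a$. Define $\Pi:\Sigma\to\Sigma$ in geodesic polar coordinates by keeping the angle and replacing $f$ with $\min(f,\kappa+3h,\pi/r-f)$. This map is $1$-Lipschitz and fixes $\{f\le\kappa+3h\}$. It satisfies
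$$
W(D(\Pi v))\le W(Dv)-|\nabla(\rho-\kappa-3h)_+|^2 .
$$

We build a competitor in $B_a$. In the outer shell of thickness $2\ell$, use $H$. In the next shell of thickness $2\ell$, use $\Pi H$ run backwards. In $B_{a-4\ell}$, use $\Pi v(ax/(a-4\ell))$. The traces match.

The shells and the dilation cost at most $C\Lambda_a\ell$. Replacing $v$ by $\Pi v$ raises the potential energy by at most $4m^2|B_a\cap\{\rho>\kappa\}|$. Minimality gives (3.8) with $\mu$ in place of the surface measure. Letting $\mu$ decrease proves the claim.

Now fix $L>0$, and put $L_1=\min(L,1)$ and $\delta=t-s$. Define
$$
\kappa_j=(1-2^{-j})L,\quad s_j=s+2^{-j}\delta,\quad w_j=(\rho-\kappa_j)_+,\quad Y_j=L^{-2}\|w_j\|^2_{H^1(B_{s_j})}.
$$
Choose $a\in(s_{j+1},s_j)$ such that
$$
\Lambda_a\le C2^j\Lambda/\delta,\qquad\|w_j\|^2_{H^1(\partial B_a)}\le C2^jL^2Y_j/\delta .
$$
Apply (3.8) with $\kappa=\kappa_j+2^{-j-2}L$ and $h=2^{-j-4}L_1$, so that $\kappa+3h\le\kappa_{j+1}$.

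The embedding $H^1(\partial B_a)\subset L^{96}$ bounds the surface measure in (3.8) by $C^{j+1}(Y_j/\delta)^{48}$. The embedding $H^1(B_{s_j})\subset L^6$ bounds both the volume in (3.8) and $L^{-2}\int_{B_a}w_{j+1}^2$ by $C^{j+1}Y_j^3$. Hence
$$
Y_{j+1}\le C^{j+1}L_1^{-4}\big(1+\Lambda^{3/2}\delta^{-14}Y_j^9\big)Y_j^3 .
$$
The bracket is bounded as long as $Y_j\le\delta^2\Lambda^{-1/6}$. By induction, $Y_j$ tends to zero geometrically if $Y_0\le cL_1^2\delta^2\Lambda^{-1/6}$ with $c$ small. In that case $\rho\le L$ on $B_s$.

Since $Y_0\le C\mathcal E/L^2$, it suffices that $L^2L_1^2\ge C\delta^{-2}(1+\mathcal E)^{1/6}\mathcal E$. This gives the stated bound. $\square$

## 4. Regularity where the energy is small

With Proposition 3.2 available, we can follow the usual excess-decay scheme (compare [Ev]).

**Proposition 4.1.** *There is $\varepsilon_0>0$ with the following property. If a rescaling $v$ has $r\le\varepsilon_0$ and $\int_{B_2}W(Dv)\le\varepsilon_0$, then $v$ is real analytic in $B_1$. There $Dv$ and each of its derivatives is bounded by a constant independent of $x_0$.*

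*Proof.* For small $|A|$ and $G=F-A$, we have
$$
\begin{gathered}
W(F)\le C\big(W(G)+|A|^2\big),\qquad|N(F)-N(A)|\le C\big(|A|^2|G|+W(G)\big),\\
(P(F)-P(A)):G\ge\tfrac12W(G).
\end{gathered} \tag{4.1}
$$
The first two inequalities follow by expanding the polynomials and using (3.1). For the third, write $M(A+tG)=M_0+2tM_1+t^2M_2$. Then
$$
(N(F)-N(A)):G=2M_0\cdot M_2+4|M_1|^2+6M_1\cdot M_2+2|M_2|^2\ge|M(G)|^2-C|A|^2|G|^2 .
$$

For a fixed centre $x_0$, define
$$
\Psi(r,A)=r+r^{-3}\int_{B_{2r}(x_0)}W(Du-A).
$$
We claim that there are $\vartheta\in(0,1/8)$ and $\varepsilon>0$ with the following property. If $r\le r_0$ and $\Psi=\Psi(r,A)$ satisfies $|A|^2+\Psi\le\varepsilon$, then there is $A'$ with
$$
|A'-A|\le C\Psi^{1/2},\qquad\Psi(\vartheta r,A')\le\tfrac12\Psi. \tag{4.2}
$$

By Poincaré's inequality and (4.1), we can choose $p$ so that the rescaling satisfies $\int_{B_2}W(Dv)+|v|^2\le C\varepsilon$. Proposition 3.2 then gives $|v|\le C\varepsilon^{1/4}$ on $B_1$.

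Choose a constant $c_0$ so that $w=v-Ax-c_0$ has mean zero on $B_1$. Then $\|w\|_{H^1(B_1)}^2\le C\Psi$. By (3.3) and (4.1),
$$
\Big|\int Dw:D\phi\Big|\le C\varepsilon^{1/2}\Psi^{1/2}\|\phi\|_{C^1}\qquad\text{for }\phi\in C_c^\infty(B_1).
$$
Apply Rellich compactness to $w/\Psi^{1/2}$. If $\varepsilon$ is small in terms of $\vartheta$, we obtain a harmonic $\bar w$ with $\|w-\bar w\|_{L^2(B_1)}^2\le\vartheta^7\Psi$.

Put $A'=A+D\bar w(0)$ and $\lambda(x)=A'x+c_0+\bar w(0)$. Interior estimates for $\bar w$ give $|A'-A|\le C\Psi^{1/2}$, and
$$
\int_{B_{4\vartheta}}|v-\lambda|^2\le C\vartheta^7\Psi,\qquad\sup_{B_1}|v-\lambda|\le C\varepsilon^{1/4},\qquad\int_{B_1}W(Dv-A')\le C\Psi .
$$

Test (3.3) with $\eta^2(v-\lambda)$, where $\eta$ is a standard cutoff between $B_{2\vartheta}$ and $B_{4\vartheta}$, and subtract the constant matrix $P(A')$. With $G=Dv-A'$, (4.1) gives
$$
\int\eta^2W(G)\le C\int\eta|\nabla\eta||v-\lambda|\big(|G|+W(G)\big)+C\int\eta^2|g||v-\lambda| .
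$$
Absorb the term containing $|G|$, and use the supremum bound in the other two. We obtain
$$
\int_{B_{2\vartheta}}W(G)\le C(\vartheta^5+\vartheta^{-1}\varepsilon^{1/4})\Psi .
$$
Thus $\Psi(\vartheta r,A')\le(\vartheta+C\vartheta^2+C\vartheta^{-4}\varepsilon^{1/4})\Psi$. Choosing $\vartheta$ and then $\varepsilon$ proves (4.2).

If $\varepsilon_0$ is small, we can iterate (4.2) at every centre in $B_{3r/2}(x_0)$, starting with radius $r/4$ and $A=0$. By Campanato's criterion, $Dv$ is small in $C^{0,\alpha}(B_{5/4})$ for some $\alpha>0$.

Since $P'(F)=\mathrm{Id}+O(|F|^2)$, the system (3.2) is analytic and strongly elliptic along this solution. Difference quotients, Schauder estimates and the analyticity theorem for elliptic systems [Mo, Ch. 6] complete the proof. $\square$

## 5. Unique continuation: proof of Theorem C

From now on, constants may depend on the minimizers under consideration.

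Proposition 4.1, applied at a fixed small radius, shows that $u$ is analytic outside a ball, with each derivative bounded there. Since $u-e\in L^6$, the function $u-e$ and all its derivatives tend to zero at infinity.

Suppose that $Z=\{u=p\}$ has positive measure. Its complement also has positive measure, since $u$ is nonconstant.

*Step 1: an estimate in the target.* We imitate the monotonicity formula for stationary varifolds, but in the target variable. Let $\Phi(y)=(\delta^2+|y-p|^2)^{1/2}$ and $\omega=(y-p)/|y-p|$. Then $|\nabla\Phi|\le1$, and
$$
D^2\Phi=\Phi^{-1}(\mathrm{Id}-\omega\otimes\omega)+\delta^2\Phi^{-3}\omega\otimes\omega .
$$
Test (3.2) with $\eta\,\nabla\Phi(u)$, where $\eta\ge0$ is a cutoff equal to $1$ on a given ball $B$. By (3.1),
$$
\int_B\frac{\delta^2|Du|^2}{\Phi(u)^3}+\frac{|M(Du)|^2}{\Phi(u)}\le C_B\qquad\text{for all }\delta>0 .
$$
The first term gives $\int_{B\cap\{|u-p|<\delta\}}|Du|^2\le C\delta$, which we sum with weights over dyadic values of $\delta$. In the second term we let $\delta\to0$. The result is
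$$
\int_B\frac{|Du|^2}{(1+|u-p|/r)^{3/2}}\le Cr\quad(r>0),\qquad\int_B\frac{|M(Du)|^2}{|u-p|}<\infty. \tag{5.1}
$$
The last integrand is understood to be zero on $Z$.

*Step 2: choosing a ball.* There are a vector $\xi\neq0$ and a bounded set $G\subset Z$ of positive measure such that $G+\xi$ misses $Z$. The continuous functions $\theta_r(x)=|Z\cap B_r(x)|/|B_r|$ converge almost everywhere to $1_Z$. So, for small $r$,
$$
\theta_r(x)>\tfrac12>\theta_r(x+\xi)
$$
on at least half of $G$. The projection of this part of $G$ onto $\xi^\perp$ has area bounded below.

The intermediate value theorem, on segments parallel to $\xi$, now gives $\lceil cr^{-2}\rceil$ disjoint balls $B_{4r}(x_i)$ with $\theta_r(x_i)=\frac12$. They lie in a fixed ball $B$.

Their total volume is $O(r)$. So the second integral in (5.1), restricted to their union, tends to zero with $r$. On one of these balls, both integrals in (5.1) are at most three times their average over the balls. The rescaling $v=v_r$ at that ball, with target centre $p$, satisfies
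$$
\int_{B_4}\frac{|Dv|^2}{(1+|v|)^{3/2}}\le C,\qquad\int_{B_4}\frac{|M(Dv)|^2}{|v|}=o(1),\qquad|B_1\cap\{v=0\}|=\tfrac12|B_1|. \tag{5.2}
$$

*Step 3: a uniform bound.* Let $U(t)=1+\sup_{B_t}|v|$, which is finite. By (5.2) and Poincaré's inequality,
$$
\int_{B_t}W(Dv)+|v|^2\le CU(t)^{3/2}\qquad(1\le t\le4).
$$
Proposition 3.2 and Young's inequality give
$$
U(s)\le\frac C{t-s}U(t)^{7/8}\le\frac12U(t)+\frac C{(t-s)^8}\qquad(1\le s<t\le4).
$$
The standard iteration lemma yields $U(3)\le C$, uniformly in $r$.

*Step 4: the contradiction.* The maps $v_r$ are now bounded in $H^1\cap L^\infty(B_3)$, and $M(Dv_r)\to0$ in $L^2(B_3)$. By (3.1) and (3.3), both $N(Dv_r)$ and $g$ tend to zero in $L^1(B_3)$.

Every $L^2(B_3)$ limit of $v_r$ is therefore harmonic. It vanishes on at least half of $B_1$, so it is zero. Test (3.3) with $\eta^2v_r$ to get
$$
\int_{B_2}W(Dv_r)\le C\int_{B_3}|v_r|\big(|Dv_r|+|N(Dv_r)|+|g|\big)\longrightarrow0 .
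$$
By Proposition 4.1, $v_r$ is analytic in $B_1$ for small $r$. An analytic map cannot vanish on exactly half of $B_1$. This contradicts (5.2). $\square$

## 6. Positive mass: proof of Theorem A

In this section $m>0$.

### 6.1 The tail has a nonzero amplitude

Let $u$ be a nonconstant minimizer. Near infinity, write $u=(\sqrt{1-|\psi|^2},\psi)$ with $\psi\in\mathbb R^n$. By (3.2), each component of $\psi$ solves the scalar equation
$$
-\operatorname{div}(\mathcal A\nabla\psi)+q\psi=0,
$$
where
$$
\mathcal A=(1+|Du|^2)\mathrm{Id}-Du^TDu,\qquad q=m^2u\cdot e-|Du|^2-2|M(Du)|^2 .
$$
The coefficients tend to $\mathrm{Id}$ and $m^2$ at infinity, and their derivatives tend to zero.

Put $[\psi]=|\psi|+|D\psi|+|D^2\psi|$. For a large $R$, interior estimates give
$$
[\psi](x)\le C\varrho^{-7/2}\|\psi\|_{L^2(B_\varrho(x))}\qquad(|x|\ge R,\ 0<\varrho\le1). \tag{6.1}
$$
For $0<\beta<m$, the function $e^{-\beta|x|}$ is a supersolution near infinity. The maximum principle and (6.1) give $[\psi]\le C_\beta e^{-\beta|x|}$.

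Choose a smooth $\varphi:\mathbb R^3\to\mathbb R^n$ equal to $\psi$ for $|x|\ge R-1$, and put $h=(-\Delta+m^2)\varphi$. The nonlinear terms of the equation are at least cubic, so
$$
|h|\le C[\varphi]^3\qquad\text{for }|x|\ge R. \tag{6.2}
$$
We can therefore define the *amplitude*
$$
a(\omega)=\int e^{m\omega\cdot x}h(x)\,dx\in\mathbb R^n,\qquad\omega\in S^2 .
$$

**Lemma 6.1.** *The amplitude is not identically zero.*

*Proof.* Suppose that $a\equiv0$. We show that $\varphi$ has compact support, contrary to Theorem C.

Let $K(\tau)=\sup e^{\tau|x|}[\varphi]$. Assume that $K(\tau)<\infty$ for some $\tau\ge0.9m$, and put $\tau'=3\tau-m/2$. By (6.2),
$$
|h|\le K'e^{-3\tau|x|},\qquad K'=C\big(e^{3R\tau}+K(\tau)^3\big),
$$
with $C$ independent of $\tau$.

In any orthonormal frame, write $x=(t,y)\in\mathbb R\times\mathbb R^2$ and take the Fourier transform in $y$. With $\kappa=(m^2+\xi\cdot\xi)^{1/2}$,
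$$
\hat\varphi(t,\xi)=\frac1{2\kappa}\int e^{-\kappa|t-s|}\hat h(s,\xi)\,ds. \tag{6.3}
$$
The function $\xi\mapsto\int e^{\kappa s}\hat h(s,\xi)\,ds$ is holomorphic in a complex neighbourhood of the real disc $\{\kappa<\tau'\}$. For small purely imaginary $\xi$, it is a value of $a$. Hence it vanishes on the whole disc.

For $\kappa<\tau'$ we may thus replace the kernel in (6.3) by $e^{-\kappa|t-s|}-e^{\kappa(s-t)}$. This kernel vanishes for $s\le t$ and has modulus at most $e^{\tau'(s-t)}$. For $\kappa\ge\tau'$, the original kernel obeys the same bound. By Plancherel's theorem and Minkowski's inequality,
$$
\|\varphi(t,\cdot)\|_2\le\frac{e^{-\tau't}}{2m}\int e^{\tau's}\|h(s,\cdot)\|_2\,ds\le CK'e^{-\tau't}.
$$
The frame was arbitrary. So (6.1), with $\varrho=(1+\tau')^{-1}$, gives
$$
K(\tau')\le C(1+\tau)^4\big(e^{3R\tau}+K(\tau)^3\big).
$$

Iterate with $\tau_0=0.9m$ and $\tau_{j+1}=3\tau_j-m/2$, so that $\tau_j\ge0.65\,m\,3^j$. The numbers $k_j=3^{-j}\max(\log K(\tau_j),R\tau_j)$ satisfy $k_{j+1}\le k_j+C(j+1)3^{-j}$, and hence are bounded. Thus
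$$
|\varphi(x)|\le\exp\big(3^j(C-0.65\,m|x|)\big)\qquad\text{for all }j .
$$
So $\varphi$ has compact support. $\square$

### 6.2 Any two minimizers bind

The idea of rotating two solitons into an attractive orientation goes back to Skyrme; see [MSS].

**Proposition 6.2.** *Let $u_1,u_2$ be nonconstant minimizers. Then some $u\in X$ satisfies*
$$
Q(u)=Q(u_1)+Q(u_2),\qquad E(u)<E(u_1)+E(u_2).
$$

*Proof.* Let $\varphi_i,h_i,a_i$ be associated with $u_i$, and let $\mathbf i=(1,0,0)$. Rotations of the domain, and rotations of the target fixing $e$, preserve $E$ and $Q$. By Lemma 6.1, we can use them to arrange that
$$
a_1(\mathbf i)\cdot a_2(-\mathbf i)>0 .
$$

For large $L$, let a superscript $L$ denote translation by $L\mathbf i$. Choose cutoffs $\chi_1(x_1)$ and $\chi_2(x_1)$ with uniformly bounded derivatives such that:

* $\chi_1=1$ for $x_1\le2L/3$, and $\chi_1=0$ for $x_1\ge2L/3+1$;
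* $\chi_2=1$ for $x_1\ge L/3$, and $\chi_2=0$ for $x_1\le L/3-1$.

Put $\psi_1=\chi_1\varphi_1$ and $\psi_2=\chi_2\varphi_2^L$. Define $u_L$ to be $u_1$ for $x_1\le L/4$, and $u_2^L$ for $x_1\ge3L/4$. In the slab between, let its chart coordinate be $\psi=\psi_1+\psi_2$.

As $L\to\infty$, the two centres $0$ and $L\mathbf i$ satisfy (2.2), and the profiles are $u_1$ and $u_2$. Lemma 2.2 gives $Q(u_L)=Q(u_1)+Q(u_2)$ for large $L$.

In the chart, the energy density is $|D\psi|^2+m^2|\psi|^2$ plus a smooth function of $(\psi,D\psi)$ that vanishes to fourth order. Use the decay estimates with $\beta=0.99m$. Cutting off each tail changes its energy by $O(L^2e^{-4\beta L/3})$. The non-quadratic cross terms are bounded by
$$
C\int_{L/4<x_1<3L/4}[\psi_1][\psi_2]\big([\psi_1]+[\psi_2]\big)^2=O(L^2e^{-3\beta L/2}).
$$
With $\mathcal B(\phi,\phi')=\int D\phi:D\phi'+m^2\phi\cdot\phi'$, we obtain
$$
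E(u_L)=E(u_1)+E(u_2)+2\mathcal B(\psi_1,\psi_2)+O(e^{-6mL/5}).
$$

The functions $\varphi_1-\psi_1$ and $\varphi_2^L-\psi_2$ have disjoint supports. Hence
$$
\mathcal B(\psi_1,\psi_2)=\int\psi_1\cdot h_2^L+\int h_1\cdot\psi_2-\int h_1\cdot\varphi_2^L .
$$
By (6.2), the first two integrals are $O(L^2e^{-5\beta L/3})$. The third equals
$$
\int\frac{e^{-m|z-L\mathbf i|}}{4\pi|z-L\mathbf i|}\,k(z)\,dz,\qquad k(z)=\int h_1(z+y)\cdot h_2(y)\,dy=O(e^{-5m|z|/2}).
$$
The region $|z|>L/2$ contributes $O(e^{-5mL/4})$. On $|z|\le L/2$, the kernel multiplied by $4\pi Le^{mL}$ is at most $2e^{m|z|}$ and tends to $e^{mz_1}$. Also $\int e^{mz_1}k=a_1(\mathbf i)\cdot a_2(-\mathbf i)$. Dominated convergence gives
$$
E(u_L)=E(u_1)+E(u_2)-\frac{e^{-mL}}{2\pi L}\big(a_1(\mathbf i)\cdot a_2(-\mathbf i)+o(1)\big).\qquad\square
$$

*Proof of Theorem A.* The case $k=0$ is trivial. For $k\ne0$, take an optimal $k$-family, which exists by Corollary 2.3. If it had at least two members, we could merge two of them by Proposition 6.2, discarding the result if its charge is zero. This would lower the total energy. So every optimal family has exactly one member, and $I_k=I_k^*$ is attained. Proposition 6.2 now gives strict subadditivity.

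Let $(u_j)$ be a minimizing sequence for $I_k$. By Lemma 2.2, its profiles of nonzero charge form an optimal family. So there is exactly one such profile $u$, and $E(u)=I_k$. After translation, $(Du_j,M(Du_j),m(u_j-e))$ converges weakly in $L^2$, and its norm converges to that of the limit. The convergence is therefore strong. $\square$

## 7. Zero mass: proof of Theorem B

Let $m=0$ and $n=3$. We bind a minimizer to its mirror image.

**Proposition 7.1.** *If $u$ is a minimizer of degree $k\neq0$, then some $\tilde u\in X$ of degree $2k$ has $E(\tilde u)<2E(u)$.*

*Proof.* Use the chart coordinate $\psi$ near infinity. Given a small $\varepsilon>0$, choose $R$ such that, on $\{|x|>R\}$, the quantities $\|\psi\|_{C^1}$, $\|D\psi\|_3$ and the energy of $u$ are all at most $\varepsilon$.

In this region the energy density is $|D\psi|^2+\mathcal R(\psi,D\psi)$, where
$$
\mathcal R=\frac{|\psi\cdot D\psi|^2}{1-|\psi|^2}+|M(Du)|^2 .
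$$
Consider a perturbation $\phi$ with $|\phi|+|D\phi|\le C\varepsilon$. The first variation of $\mathcal R$ is bounded by $C\varepsilon(|D\psi||D\phi|+|D\psi|^2|\phi|)$. The Taylor remainder is bounded by $C(\varepsilon|D\phi|^2+|D\psi|^2|\phi|^2)$.

Take a logarithmic cutoff $0\le\chi\le1$ that vanishes on $B_{2R}$, equals $1$ outside some $B_t$, and satisfies $\|\nabla\chi\|_3+\|\nabla\chi\|_\infty\le\varepsilon$. Put
$$
D_a=\int_{x_1>t}|\nabla\psi^a|^2,\qquad\mathcal D=D_1+D_2+D_3 .
$$
By Theorem C, $\mathcal D>0$. Choose $a$ with $D_a\le\mathcal D/3$. Let $\iota$ be the target reflection that changes the sign of $\psi^a$, and let $\bar x$ be the reflection of $x$ in the plane $\{x_1=t\}$. Define
$$
\phi(x)=\iota\psi(x)\quad(x_1\ge t),\qquad\phi(x)=\chi(x)\,\iota\psi(\bar x)\quad(x_1<t).
$$
Sobolev's inequality on a half-space gives
$$
\|\phi\|_6^2\le C\mathcal D,\qquad\int_{x_1<t}|D\phi|^2\le(1+C\varepsilon)\mathcal D,\qquad\int_{|x|>R}|D\psi|^2|\phi|^2\le C\varepsilon^2\mathcal D .
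$$

The first variation of $E$ in the direction $\phi$ vanishes, as one sees by cutting $\phi$ off at infinity. Its part over $\{x_1>t\}$ is $2(\mathcal D-2D_a)+O(\varepsilon\mathcal D)$. Its part over $\{x_1<t\}$ is therefore the negative of this.

On $\{x_1<t\}$, let $\tilde u$ be $u$ with $\psi$ replaced by $\psi+\phi$. Then, for small $\varepsilon$,
$$
\begin{aligned}
E(\tilde u;\{x_1<t\})&\le\big(E(u)-\mathcal D\big)-2(\mathcal D-2D_a)+\mathcal D+C\varepsilon\mathcal D\\
&\le E(u)-\big(\tfrac23-C\varepsilon\big)\mathcal D<E(u).
\end{aligned}
$$
On the plane, $\psi+\phi=\psi+\iota\psi$ is fixed by $\iota$. So the rule $\tilde u(x)=\iota\tilde u(\bar x)$ extends $\tilde u$ to a map in $X$ with energy less than $2E(u)$.

The two reflections together preserve the Jacobian. Since $\tilde u=u$ on $B_R$, the bound $6|J|\le W$ gives $Q(\tilde u)=2k+O(\varepsilon)$. By integrality, $Q(\tilde u)=2k$. $\square$

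*Proof of Theorem B.* Two members of an optimal family with the same degree have the same energy. Proposition 7.1 would replace them by a single map of smaller total energy. So the degrees in an optimal family are distinct. By Corollary 2.3, every nonzero integer is a sum of distinct attained degrees.

Inverse stereographic projection has quadratic energy $12\pi^2$ and quartic energy $6\pi^2$. Optimizing its scale gives $I_1\le12\sqrt2\,\pi^2$. The degrees $k_i$ of an optimal $2$-family therefore satisfy
$$
\sum|k_i|\le\frac{2I_1}{12\pi^2}\le2\sqrt2<3 .
$$
They are distinct and sum to $2$, so the family consists of a single minimizer of degree $2$. A reflection of the domain gives degree $-2$. $\square$
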